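\documentclass{amsart}

\usepackage{amsmath, amssymb}

\newcommand{\bbN}{\mathbb N}
\newcommand{\bbC}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cBH}{\mathcal B(H)}
\newcommand{\cKH}{\mathcal K(H)}
\newcommand{\cCH}{\mathcal C(H)}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\title{All automorphisms of nonseparable Calkin algebras are inner}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that the Calkin algebra of a nonseparable complex Hilbert space
has no outer automorphisms. Farah's theorem that under the Proper Forcing Axiom
no Calkin algebra has an outer automorphism is thereby reduced to its previously
known separable case. The proof is short, and its only set-theoretic
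ingredient is a recursion of length $\omega_1$.
\end{abstract}

\maketitle

Let $H$ be a complex Hilbert space of infinite dimension. Its Calkin algebra
$\cCH$ is the quotient of the algebra $\cBH$ of bounded operators by the ideal
$\cKH$ of compact operators. For separable $H$, the question of Brown, Douglas
and Fillmore \cite{BDF} whether $\cCH$ has an outer automorphism cannot be decided in
ZFC (\cite{PhWe}, \cite{Fa:Sep}). In \cite{Fa:AllAll} Farah turned to
nonseparable spaces. He ruled out outer automorphisms in dimension $\aleph_1$
using Martin's Axiom (MA) and Todorcevic's Axiom (TA, also called the Open
Coloring Axiom), and in all dimensions using the Proper Forcing Axiom (PFA).
We show that in the nonseparable case none of these axioms is needed.

\begin{thm}\label{T0}
If $H$ is nonseparable, then every automorphism of $\cCH$ is inner.
\end{thm}

\begin{thm}\label{T1}
Assume PFA, or only TA. Then for every infinite-dimensional Hilbert space $H$,
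every automorphism of $\cCH$ is inner.
\end{thm}

These statements include Theorems 1 and 2 of \cite{Fa:AllAll}, respectively.
Theorem~\ref{T0} also answers, in the negative, the question whether it is consistent that $\cCH$
has an outer automorphism for some nonseparable $H$. This was asked
in \cite[\S6]{Fa:AllAll} and again in \cite[\S1]{FaMcSc} and \cite[\S8]{FGVV}.

The proof of Theorem~\ref{T0} uses only textbook operator theory.
The separable instance of Theorem~\ref{T1} is the main result of \cite{Fa:Sep}.
It is quoted in \cite{Fa:AllAll} and we quote it too, but here it
plays no part in the nonseparable case.

\begin{thm}[Farah]\label{T2}
Assume TA. If $H$ is separable and infinite-dimensional, then every
automorphism of $\cCH$ is inner. \qed
\end{thm}

The argument of \cite{Fa:AllAll}, which to our knowledge is the only earlier
one, follows Veli\v ckovi\'c's treatment of $\cP(\kappa)/\Fin$ in
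\cite[\S4]{Ve}. Theorem~\ref{T2} provides operators that implement a given
automorphism $\Phi$ on the corners associated with separable subspaces, and
these operators are arranged into a metric $\omega_1$-tree. A branch
is obtained from MA, by adding a generic operator and specializing an auxiliary tree. Larger
dimensions are reflected to $\aleph_1$ by PFA.

We do not patch local implementations together. Instead we fix one isometry
$s$ whose cokernel has the same dimension as $H$, and an isometry $t$ that represents its image
under $\Phi$. If an operator commutes with $s$ and $s^*$, then its image
commutes with $t$ and $t^*$ modulo the compacts. The main point is that, for
operators with separable range supported away from a fixed separable subspace,
the image has a representative for which the commutation is exact.
A compact operator that commutes with $t$ vanishes on $\ker t^*$, so the
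restriction of this representative to $\ker t^*$ is unique. Uniqueness makes
the restriction linear and multiplicative. We thus obtain a *-homomorphism
that lifts a large part of $\Phi$, and this forces $\Phi$ to be inner.

Several ingredients have precedents. In Lemma~\ref{L.Comm} we add up
$\aleph_1$ orthogonal counterexamples, as Larson and McKenney do for quotients of
$\cP(\lambda)$ in \cite[Lemma~3.2]{LaMc}. The observation that countably many
relations modulo finite become exact outside a countable set is familiar from
that paper and from work on the Katowice problem (see \cite{CDHV}).
Shelah and Stepr\=ans \cite{ShSt} proved in ZFC that, for $\kappa$ below the first
inaccessible, automorphisms of $\cP(\kappa)/\Fin$ are trivial off a set of size at most
$2^{\aleph_0}$. The use of an isometry to pass from a corner to the whole
algebra in Lemma~\ref{L.Inner} comes from \cite{Fa:Sep} (see also
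\cite[\S3]{FaMcSc}).

\subsection*{The structure of the paper}
Standard material on ideals and on inner automorphisms is recalled, with proofs,
in \S\ref{S.Sep} and \S\ref{S.Inner}. The lemma on exact commutation is in
\S\ref{S.I}, and in \S\ref{S.II} we apply it to an isometry and obtain
Theorem~\ref{T0}. Theorem~\ref{T1} is deduced in \S\ref{S.T1}, and
\S\ref{S.Concluding} compares $\cCH$ with some related quotients.

As in \cite{Fa:AllAll}, automorphisms preserve the adjoint, and $\Phi$ is
\emph{inner} if it equals $\Ad u\colon x\mapsto uxu^*$ for a unitary
$u\in\cCH$. We write $\pi$ for the quotient map and $\dot a$ for $\pi(a)$, and
we call $a$ a \emph{lift} of $\dot a$. For $s\in\cBH$ let
\[
\cM_s=\{a\in\cBH: as=sa\text{ and }as^*=s^*a\}.
\]
This is a strongly closed *-algebra. Infinite sums of operators are taken in the
strong operator topology.

\section{Operators with separable range}\label{S.Sep}

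Let $\cJ$ be the set of all operators in $\cBH$ with separable range. It is a
self-adjoint two-sided ideal that includes $\cKH$. Let $\cI=\pi[\cJ]$, and note
that every lift of an element of $\cI$ belongs to $\cJ$.

\begin{lemma}\label{L.Cover}
If $F\subseteq\cJ$ is countable and $s\in\cBH$, then some projection
$p\in\cJ\cap\cM_s$ satisfies $pap=a$ for all $a\in F$.
\end{lemma}

\begin{proof}
Consider the smallest closed subspace that is invariant under $s$ and $s^*$ and
includes the ranges of $a$ and $a^*$ for all $a\in F$. It is separable, and the
projection onto it is as required.
\end{proof}

\begin{lemma}\label{L.Orth}
If $c\in\cJ$ and $r_\alpha$, for $\alpha<\omega_1$, are pairwise orthogonal
projections, then $cr_\alpha=0$ for all but countably many $\alpha$.
\end{lemma}

\begin{proof}
By Bessel's inequality, each vector is annihilated by all but countably many
$r_\alpha$. Applying this to a countable dense subset of the range of $c^*$, we
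get $r_\alpha c^*=0$ for all but countably many $\alpha$.
\end{proof}

\begin{lemma}\label{L.Ideal}
The following hold.
\begin{enumerate}
\item[(a)] If $x\in\cCH$ and $xy=0$ for all $y\in\cI$, then $x=0$.
\item[(b)] $\cI$ is the smallest nonzero two-sided ideal of $\cCH$. In particular,
every automorphism of $\cCH$ maps $\cI$ onto $\cI$.
\item[(c)] The center of $\cCH$ is $\bbC$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $b\in\cBH$ is not compact. For some $\e>0$ the spectral projection of
$|b|$ corresponding to $[\e,\infty)$ has infinite rank. Hence $b$ is bounded
below on the range of a noncompact projection $p\in\cJ$, and so $cbp=p$ for some
$c\in\cBH$. In particular $\dot b\dot p\neq0$, which proves (a). Every
projection in $\cJ$ has the form $vpv^*$, so $p$ generates $\cJ$ as an ideal.
The ideal generated by $\dot b$ therefore includes $\cI$, which proves~(b).

If (c) fails, then the Gelfand representation of the center gives nonzero central
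elements $x$ and $z$ with $xz=0$. By (b) the ideal $z\cCH$ includes $\cI$.
Thus $x$ annihilates $\cI$, contradicting (a).
\end{proof}

\section{Inner automorphisms}\label{S.Inner}

The next lemma combines two classical arguments. One shows that the Calkin algebra has no
nonzero representation on a separable space, and the other that representations of
the compact operators are spatial.

\begin{lemma}\label{L.Inner}
Let $\Phi$ be an automorphism of $\cCH$. Suppose there are an isometry
$w\in\cBH$ and a *-homomorphism $\Theta\colon\cJ\to\cBH$ such that $\Theta(a)$
is a lift of $\Phi(\dot w\dot a\dot w^*)$ for every $a\in\cJ$. Then $\Phi$ is inner.
\end{lemma}

\begin{proof}
By Lemma~\ref{L.Ideal}(b), $\Theta$ maps $\cJ$ into $\cJ$. Also,
$\Theta(a)\neq0$ whenever $a$ is not compact.

We claim that $\Theta$ does not vanish on all projections of rank one.
Fix an orthonormal sequence $(e_n)_{n\in\bbN}$ and infinite sets
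$A_\alpha\subseteq\bbN$, for $\alpha<\omega_1$, with pairwise finite
intersections. Let $p$ and $p_\alpha$ be the projections onto the closed spans
of $\{e_n:n\in\bbN\}$ and $\{e_n:n\in A_\alpha\}$, respectively. If the claim fails, then
the projections $\Theta(p_\alpha)$ are pairwise orthogonal. But
$\Theta(p)\Theta(p_\alpha)=\Theta(p_\alpha)\neq0$ for all $\alpha$, which
contradicts Lemma~\ref{L.Orth}.

Write $\xi\odot\eta$ for the operator $\zeta\mapsto\langle\zeta,\eta\rangle\xi$.
By the claim there are unit vectors $\xi_0$ and $\eta_0$ such that
$\Theta(\xi_0\odot\xi_0)\eta_0=\eta_0$. Define a linear map $v\colon H\to H$ by
\[
v\xi=\Theta(\xi\odot\xi_0)\eta_0 .
\]
Since $(\xi\odot\xi_0)^*(\xi\odot\xi_0)=\|\xi\|^2\,\xi_0\odot\xi_0$, the map $v$ is
an isometry. Since $a(\xi\odot\xi_0)=(a\xi)\odot\xi_0$, we have
$va=\Theta(a)v$ for all $a\in\cJ$. With $u=\Phi(\dot w^*)\dot v$ this gives
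\[
\dot vy=\Phi(\dot wy\dot w^*)\dot v=\Phi(\dot w)\Phi(y)u
\qquad\text{for all }y\in\cI .
\]
The left-hand side is nonzero when $y\neq0$, so $u\neq0$. Multiplying on the
left by $\Phi(\dot w^*)$ we obtain $uy=\Phi(y)u$ for all $y\in\cI$.

Now let $x\in\cCH$. For every $y\in\cI$ we have
$uxy=\Phi(x)\Phi(y)u=\Phi(x)uy$, and hence $ux=\Phi(x)u$ by
Lemma~\ref{L.Ideal}(a). Applying this to $x^*$ and taking adjoints, we also get
$xu^*=u^*\Phi(x)$. Therefore $u^*u$ commutes with every $x$ and $uu^*$ commutes with every
$\Phi(x)$. By Lemma~\ref{L.Ideal}(c), $u^*u=uu^*=\|u\|^2$. So $u/\|u\|$ is a
unitary, and it implements $\Phi$.
\end{proof}

\section{Proof of Theorem~\ref{T0}, part I: Commutants}\label{S.I}

\begin{lemma}\label{L.Comm}
Let $\Phi$ be an automorphism of $\cCH$ and let $s,t\in\cBH$ satisfy
$\Phi(\dot s)=\dot t$. Then there is a projection $p\in\cJ\cap\cM_s$ such that
$\Phi(\dot a)$ has a lift in $\cM_t$ whenever $a\in\cJ\cap\cM_s$ and $ap=pa=0$.
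\end{lemma}

\begin{proof}
Suppose there is no such $p$. By recursion on $\alpha<\omega_1$ we choose a projection
$q_\alpha\in\cJ\cap\cM_t$, a projection $p_\alpha\in\cJ\cap\cM_s$, and an
operator $a_\alpha\in\cJ\cap\cM_s$ of norm one, in this order. Writing
$a_{<\alpha}=\sum_{\beta<\alpha}a_\beta$, we require the following.
\begin{enumerate}
\item\label{I.q} $\Phi(\dot a_{<\alpha})\dot q_\alpha=\Phi(\dot a_{<\alpha})$,
and $q_\beta\leq q_\alpha$ for all $\beta<\alpha$.
\item\label{I.p} $\Phi(\dot p_\alpha)\dot q_\alpha=\dot q_\alpha$, and
$p_\beta\leq p_\alpha$ and $p_\alpha a_\beta p_\alpha=a_\beta$ for all $\beta<\alpha$.
\item\label{I.a} $a_\alpha p_\alpha=p_\alpha a_\alpha=0$, and
$\Phi(\dot a_\alpha)$ has no lift in $\cM_t$.
\end{enumerate}
Consider stage $\alpha$. By the earlier instances of \eqref{I.p} and \eqref{I.a}, the
countably many operators $a_\beta$, for $\beta<\alpha$, are supported on
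pairwise orthogonal separable subspaces. Hence $a_{<\alpha}$ is well defined and
belongs to $\cJ$. By Lemma~\ref{L.Ideal}(b), both $\Phi$ and $\Phi^{-1}$ preserve $\cI$.
We can therefore obtain $q_\alpha$ by applying Lemma~\ref{L.Cover} to $t$ and the
set consisting of a lift of $\Phi(\dot a_{<\alpha})$ and all earlier
$q_\beta$. We then obtain $p_\alpha$ by applying it to $s$ and the set consisting of
a lift of $\Phi^{-1}(\dot q_\alpha)$ and all earlier $p_\beta$ and $a_\beta$.
Since the conclusion of the lemma fails for $p_\alpha$, there is $a_\alpha$
as in \eqref{I.a}. It is nonzero, so we may normalize it.

The orthogonal sum $a=\sum_{\alpha<\omega_1}a_\alpha$ has norm one and belongs to
$\cM_s$. Let $b$ be a lift of $\Phi(\dot a)$. By \eqref{I.p} and \eqref{I.a} we
have $ap_\alpha=a_{<\alpha}$, and so \eqref{I.p} and \eqref{I.q} give
\[
\dot b\dot q_\alpha=\Phi(\dot a)\Phi(\dot p_\alpha)\dot q_\alpha
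=\Phi(\dot a_{<\alpha})\dot q_\alpha=\Phi(\dot a_{<\alpha}).
\]
The projections $r_\alpha=q_{\alpha+1}-q_\alpha$ are pairwise orthogonal and belong to
$\cM_t$. Subtracting the displayed equality for $\alpha$ from the one for
$\alpha+1$ shows that $br_\alpha$ is a lift of $\Phi(\dot a_\alpha)$.

Since $a\in\cM_s$ and $\Phi(\dot s)=\dot t$, the operators $bt-tb$ and
$bt^*-t^*b$ are compact. By Lemma~\ref{L.Orth} there is $\alpha$ such that
\[
(bt-tb)r_\alpha=(bt^*-t^*b)r_\alpha=0.
\]
As $r_\alpha$ commutes with $t$ and $t^*$, this says that
$br_\alpha\in\cM_t$, contradicting \eqref{I.a}.
\end{proof}

\section{Proof of Theorem~\ref{T0}, part II: A multiplicative lifting}\label{S.II}

Let $H$ be nonseparable and let $\Phi$ be an automorphism of $\cCH$. We shall
find $w$ and $\Theta$ as in Lemma~\ref{L.Inner}.

\subsection{Two isometries}
Since $H\cong H\oplus H$, there is an isometry $s\in\cBH$ such that $\ker s^*$ has the
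same dimension as $H$.

Then $\Phi(\dot s)$ lifts to an isometry $t$. To see this, let $b=t_0|b|$ be the polar
decomposition of any lift. Since $b^*b-1$ is compact, so is $|b|-1$. Thus the
partial isometry $t_0$ is a lift of $\Phi(\dot s)$ with finite-dimensional kernel. The space $\ker t_0^*$ is
infinite-dimensional, because $\Phi(\dot s)$ is not a unitary. We obtain $t$ by adding to $t_0$ a
partial isometry with initial space $\ker t_0$ and range included in $\ker t_0^*$.

\begin{lemma}\label{L.Unique}
If $c\in\cM_t$ is compact, then $c(1-tt^*)=0$.
\end{lemma}

\begin{proof}
Let $\xi\in\ker t^*$ be a unit vector. The vectors $t^n\xi$, for $n\geq0$, are
orthonormal, and therefore $\|c\xi\|=\|t^nc\xi\|=\|ct^n\xi\|\to0$.
\end{proof}

\subsection{The lifting}
Let $p$ be the projection that Lemma~\ref{L.Comm} provides for $s$ and $t$. It commutes with $1-ss^*$ and its
range is separable. Since $H$ is nonseparable, the range of the projection $(1-ss^*)(1-p)$ has the same
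dimension as $H$. Let $w$ be an isometry of $H$ onto this range.

We have $s^*w=0$, so the isometries $s^nw$, for $n\geq0$, have pairwise orthogonal
ranges. Hence
\[
\sigma(a)=\sum_{n\geq0}(s^nw)\,a\,(s^nw)^*
\]
defines a *-homomorphism $\sigma\colon\cJ\to\cJ$. From $w^*s=0$ and
$ps^nw=s^npw=0$ we get
\[
\sigma(a)s=s\sigma(a),\qquad
\sigma(a)(1-ss^*)=waw^*,\qquad
\sigma(a)p=p\sigma(a)=0.
\]
The first equality, applied to $a$ and to $a^*$, shows that $\sigma(a)\in\cM_s$.

Fix $a\in\cJ$. By the choice of $p$, there is a lift $d\in\cM_t$ of
$\Phi(\pi(\sigma(a)))$. Let
\[
\Theta(a)=d(1-tt^*).
\]
Two such lifts differ by a compact element of $\cM_t$, so by
Lemma~\ref{L.Unique} the operator $\Theta(a)$ does not depend on the choice
of~$d$. If $d$ and $d'$ serve for $a$ and $a'$ and $\lambda\in\bbC$, then
$d+\lambda d'$, $dd'$ and $d^*$ serve for $a+\lambda a'$, $aa'$ and $a^*$.
Since $1-tt^*$ is a projection that commutes with every element of $\cM_t$, it follows that
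$\Theta\colon\cJ\to\cBH$ is a *-homomorphism. Finally,
\[
\pi(\Theta(a))=\Phi(\pi(\sigma(a)))\,\Phi(1-\dot s\dot s^*)
=\Phi(\dot w\dot a\dot w^*).
\]
Lemma~\ref{L.Inner} now implies that $\Phi$ is inner, and Theorem~\ref{T0} is proved. \qed

\section{The proof of Theorem~\ref{T1}}\label{S.T1}

Since PFA implies TA (see \cite[\S8]{To}), we may assume TA. Apply
Theorem~\ref{T2} if $H$ is separable and Theorem~\ref{T0} if it is not. \qed

\section{Concluding remarks}\label{S.Concluding}

Nonseparability was used only in the choice of $w$. For separable $H$,
Lemma~\ref{L.Comm} holds trivially with $p=1$, and the Continuum Hypothesis
yields outer automorphisms (\cite{PhWe}). By Theorem~\ref{T0}, none of these
extends to the Calkin algebra of a nonseparable space. Indeed, if $\Ad u$ maps a
corner $\dot p\cCH\dot p$ onto itself, then $u$ commutes with $\dot p$, and $u\dot p$ is a unitary of that
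corner which implements the restriction.

Closely related quotients behave differently. Let $H$ have dimension
$\aleph_1$. Then $\cBH/\cJ$ has outer automorphisms if $2^{\aleph_1}=\aleph_2$,
and $\cJ/\cKH$ has them under the Continuum Hypothesis (\cite{FaMcSc}).
Our argument does not apply to either: it needs $\cJ$ to be larger than the ideal being
factored out, and it needs operators outside $\cJ$, such as $s$.
Po\'or and Zhang \cite{PoZh} have shown, relative to an inaccessible cardinal,
that TA together with $\mathrm{MA}_{\aleph_1}$ is consistent with a nontrivial
automorphism of $\cP(\kappa)/\Fin$ for the least inaccessible~$\kappa$.
So PFA cannot be weakened to TA in Veli\v ckovi\'c's theorem. The feature
of $\cCH$ that has no Boolean counterpart is that the shift $\dot s$ is
an element of the algebra, so that $\Phi$ can be applied to it.

\end{document}
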